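\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\VMO}{\mathrm{VMO}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\Delta}
\renewcommand{\O}{\Omega}

\title[Flow of Liquid Crystals with Rough Data]
{Global Solution and Weak-Strong Uniqueness for the Incompressible Flow of Liquid Crystals with Data in $\BMO^{-1}\times\BMO$}
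\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Liquid crystal, Navier-Stokes equations, bounded domain, Koch-Tataru solution, weak-strong uniqueness}

\begin{document}

\begin{abstract}
The incompressible flow of nematic liquid crystals is studied in a bounded three-dimensional domain with the no-slip condition. A global strong solution is obtained when the initial velocity is small in $\BMO^{-1}$ and the initial director is small in $\BMO$. If the data have finite energy, every weak solution coincides with this solution, and no further regularity is needed. For the Navier-Stokes equations in $\R^3$, the same argument proves Barker's conjecture that Leray-Hopf solutions with data in $L^2\cap\VMO^{-1}$ are unique for a short time.
\end{abstract}
\maketitle

\section{Introduction}

A nematic liquid crystal is a fluid of rod-like molecules which tend to point in a common direction. The flow carries this direction along, and its distortion exerts a stress on the fluid. With unit coefficients and zero penalty function, the model of Lin-Liu \cite{LL} for the velocity $u$, the director $d\in\R^3$ and the pressure $P$ is
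\begin{subequations}\label{sys}
\begin{align}
&u_t+u\cdot\nabla u-\D u+\nabla P=-\Dv(F^\top F),\qquad \Dv u=0,\label{sysu}\\
&d_t+u\cdot\nabla d=\D d,\qquad F=\nabla d.\label{sysd}
\end{align}
\end{subequations}
For constant $d$ these are the Navier-Stokes equations.

Let $\O\subset\R^3$ be a bounded domain with $C^3$ boundary. \emph{Problem} (D) consists of \eqref{sys} and
\[
(u,d)|_{t=0}=(u_0,d_0),\qquad u|_{\partial\O}=0,\qquad d|_{\partial\O}=\text{const}.
\]
Since constants can be added to $d$, we take the boundary value to be $0$. Hu and Wang \cite{HW} differentiate \eqref{sysd} and solve \emph{Problem} (F), which consists of \eqref{sysu} and
\[
F_t+u\cdot\nabla F+F\nabla u=\D F,\qquad (u,F)|_{t=0}=(u_0,\nabla d_0),\qquad (u,F)|_{\partial\O}=0.
\]
The two problems differ, because (D) prescribes only the tangential part of $F$ on $\partial\O$. Our existence theorem covers both.

In \cite{HW}, Problem (F) is solved globally when $(u_0,\nabla d_0)$ is small in $B^{2(1-1/p)}_{q,p}$ with $q>3$, and weak-strong uniqueness is proved for data in that space. For the related model with $|d|=1$, strong solutions in bounded domains were constructed in \cite{HNPS}, and for critical data in $L^3\times W^{1,3}$ in \cite{CHT}. For the Navier-Stokes equations with the no-slip condition, the theory reaches the critical spaces $B^{-1+3/q}_{q,\infty}$ with $q<\infty$; see \cite{FGH}, and \cite{CJ} for the half-space. In the whole space, Koch and Tataru \cite{KT} treated the larger space $\BMO^{-1}$, and C.~Wang \cite{W} extended their theorem to liquid crystals. In the still larger space $\dot B^{-1}_{\infty,\infty}$ the equations are ill-posed \cite{BP}. We know of no earlier version of the Koch-Tataru theorem with a no-slip boundary, even for constant $d$.

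Weak-strong uniqueness at this level has been open even for the Navier-Stokes equations in $\R^3$. After the work of Chemin \cite{Ch}, Barker \cite{B1} proved short-time uniqueness of Leray-Hopf solutions for
\[
u_0\in L^2\cap\VMO^{-1}\cap\dot B^{s}_{q,q},\qquad 3<q<\infty,\quad -1+\tfrac2q<s<0.
\]
Lemari\'e-Rieusset \cite{LR} relaxed the last condition for suitable solutions. Barker conjectured that it can be dropped; see \cite[Conjecture (C)]{B2}, \cite[Question 1]{LR}, and also \cite[Remark 1.2]{HN}.

In this paper we prove the Koch-Tataru theorem in $\O$ for (D) and (F), and we prove weak-strong uniqueness for (D) with no extra condition. For existence, we subtract a solution in $\R^3$ and show that the remainder is bounded by $C(\operatorname{dist}(x,\partial\O)+\sqrt t)^{-1}$. For uniqueness, the obstacle is that $\|u(t)\|_\infty^2$ may fail to be integrable at $t=0$. We compare a weak solution $v$ with a deformation $\tilde u$ of $u$, obtained by moving $u$ along the flow of (a regularization of) $v-\tilde u$. This cancels the term which requires Gr\"onwall's inequality. The errors it creates are commutators, and the dissipation absorbs them.

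Comparing solutions along particle paths is a known device in uniqueness proofs, see Hoff \cite{Ho}, and our deformation resembles the paracomposition of Alinhac \cite{Al}. Commutator estimates of the type we use come from work on mixing by Sobolev flows \cite{SSS,Le,HS}.

Section 2 contains the statements and Section 3 the linear tools. Local and global existence are proved in Sections 4 and 5, and weak-strong uniqueness in Section 6.

\section{Main Results}

We write $\|\cdot\|_p$ for the $L^p$ norm and $[\cdot]_\alpha$ for the H\"older seminorm in $x$. The subscript $\sigma$ indicates solenoidal fields, and $V=H^1_{0,\sigma}(\O)$. Let $\PP$ be the Helmholtz projection of $\O$, $A$ the Stokes operator, $\D_\O$ the Dirichlet Laplacian, and $e^{t\D}$ the heat semigroup of $\R^3$. Put
\[
\rho(x)=\operatorname{dist}(x,\partial\O),\qquad m_t=(1+\rho/\sqrt t)^{-4}.
\]
For a tempered distribution $a$ on $\R^3$ and $0<R\le\infty$, let
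\[
\langle a\rangle_R^2=\sup_{x,\ r^2<R}r^{-3}\int_0^{r^2}\!\!\int_{B(x,r)}|e^{t\D}a|^2 .
\]
By \cite{KT}, $\langle a\rangle_\infty$ is the norm of $\BMO^{-1}=\Dv\BMO$. The closure $\VMO^{-1}$ of the test functions consists of distributions with $\langle a\rangle_R\to0$ as $R\to0$.

\begin{Definition}
The data $(u_0,d_0)$ are \emph{$\e$-small} if $u_0$ is divergence-free in $\R^3$ and supported in $\overline\O$,
\[
\|u_0\|_{\BMO^{-1}(\R^3)}+\|d_0\|_{\BMO(\R^3)}\le\e,
\]
and, for Problem (D), $d_0=0$ outside $\O$. They are \emph{regular} if $u_0\in C^\infty_{c,\sigma}(\O)$, and $d_0\in C_c^\infty(\O)$ for (D) or $d_0\in C_c^\infty(\R^3)$ for (F).
\end{Definition}

For $0<T\le1$ define
\begin{align*}
\|h\|_{X_T}&=\sup_{t\le T}\big(t^{\frac12}\|h\|_\infty+t\|\nabla h\|_\infty\big)+\sup_{x,\ r^2\le T}\Big(r^{-3}\int_0^{r^2}\!\!\int_{B(x,r)\cap\O}|h|^2\Big)^{\frac12},\\
\|h\|_{Y_T}&=\sup_{t\le T}\big(t\|h\|_\infty+t^{\frac32}\|\nabla h\|_\infty\big)+\sup_{x,\ r^2\le T}r^{-3}\int_0^{r^2}\!\!\int_{B(x,r)\cap\O}|h|,\\
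\|(u,F)\|_{E_T}&=\|u\|_{X_T}+\|F\|_{X_T}+\sup_{t\le T}t\|m_t^{-1}\curl F\|_\infty .
\end{align*}
The curl acts on rows, so the last term vanishes for (D). We use $X_T$ and $Y_T$ on $\R^3$ as well. The nonlinear terms are expressed through
\begin{equation}\label{nonl}
G=-u\otimes u-F^\top F,\qquad g=-Fu,\qquad f_{ik}=-u_j(\partial_jF_{ik}-\partial_kF_{ij}).
\end{equation}
Indeed $u\cdot\nabla F+F\nabla u=-\nabla g-f$. The equations take the integral form
\begin{subequations}\label{mild}
\begin{align}
u(t)&=e^{-tA}u_0+\int_0^te^{-(t-s)A}\PP\Dv G\,ds,\label{mu}\\
d(t)&=e^{t\D_\O}d_0+\int_0^te^{(t-s)\D_\O}g\,ds,\quad F=\nabla d&&\text{for (D)},\label{md}\\
F(t)&=e^{t\D_\O}\nabla d_0+\int_0^te^{(t-s)\D_\O}(\nabla g+f)\,ds&&\text{for (F)}.\label{mF}
\end{align}
\end{subequations}
For $t>0$ both semigroups map $L^2$ into $C_0^1=\{\phi\in C^1(\overline\O):\phi|_{\partial\O}=0\}$, so they act by duality on $(C^1_0)'$. This defines the data terms. It also defines the integrals near $s=0$, since $G$, $g$ and $\rho f$ are integrable on $\O\times(0,T)$ when the $E_T$ norm is finite.

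By a \emph{strong solution} we mean a solution $(u,F)$ of \eqref{nonl}--\eqref{mild} with finite $E_{T'}$ norm for some $T'>0$, which is continuous and locally bounded in $W^{1,\infty}(\O)$ for $t>0$. By maximal regularity it satisfies the differential equations almost everywhere, with a suitable pressure.

\begin{Theorem}\label{T1}
There are $\e_0,\delta_0,\lambda,C>0$, depending only on $\O$, such that the following holds for each of the Problems {\rm(D)} and {\rm(F)}.
\begin{enumerate}
\item If $(u_0,d_0)$ is a sum of $\e_0$-small data and regular data, there is a strong solution on some interval $(0,T]$ with $\|(u,F)\|_{E_T}\le C\e_0\le\delta_0$. It is the only strong solution with $\|(u,F)\|_{E_{T'}}\le\delta_0$ for some $T'>0$.
\item If $(u_0,d_0)$ is $\e$-small with $\e\le\e_0$, the solution is global and
\begin{equation}\label{glob}
\|(u,F)\|_{E_1}+\sup_{t\ge1}e^{\lambda t}\|(u,F)(t)\|_{W^{1,\infty}}\le C\e .
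\end{equation}
\item Consider {\rm(F)} in case {\rm(2)}, and let $1<p<\infty$, $3<q<\infty$. If
\[
u_0\in(L^q_\sigma,D(A_q))_{1-\frac1p,p},\qquad \nabla d_0\in(L^q,W^{2,q}\cap W_0^{1,q})_{1-\frac1p,p},
\]
with norms of any size, then $(u,F)\in W^{1,p}(0,T;L^q)\cap L^p(0,T;W^{2,q})$ for all $T>0$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
Part (3) is the global conclusion of \cite[Theorem 2.1]{HW} under a weaker smallness condition. For example, it applies to $d_0=\e\varphi(x)\sin(kx_1)$ and $u_0=\curl d_0$, where $\varphi\in C_c^\infty(\O;\R^3)$, with $\e$ independent of $k$. Part (2) allows any measurable $d_0$ which is uniformly close to a constant (the boundary value, for (D)). Part (1) covers all data in $L^3_\sigma\times W_0^{1,3}$.
\end{Remark}

Following \cite{LL}, a \emph{weak solution} of (D) with data $(v_0,d_0)\in L^2_\sigma\times H_0^1$ is a distributional solution
\[
(v,n)\in C_w([0,T];L^2_\sigma\times H^1_0)\cap L^2(0,T;V\times H^2)
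\]
which takes these data and satisfies, for all $t$, the energy inequality
\begin{equation}\label{Lam}
\Lambda(t):=\tfrac12\|(v_0,\nabla d_0)\|_2^2-\tfrac12\|(v,\nabla n)(t)\|_2^2-\int_0^t\|(\nabla v,\D n)\|_2^2\,ds\ge0 .
\end{equation}

\begin{Theorem}\label{T2}
Let $(u,d)$ be the solution of {\rm(D)} in Theorem \ref{T1}, with $\e_0$ small enough, and suppose $(u_0,d_0)\in L^2_\sigma\times H^1_0$. For every $v_0\in L^2_\sigma$ and every weak solution $(v,n)$ with data $(v_0,d_0)$,
\begin{equation}\label{stab}
\|(v-u)(t)\|_2+\|\nabla(n-d)(t)\|_2\le C(\O)\|v_0-u_0\|_2 .
\end{equation}
This holds for $t\le T$ in case {\rm(1)} and for all $t$ in case {\rm(2)}. In particular, every weak solution with data $(u_0,d_0)$ equals $(u,d)$ there.
\end{Theorem}

\begin{Theorem}\label{T3}
There are absolute constants $\e_1,C>0$ with the following property. Let $u_0\in L^2_\sigma(\R^3)$ satisfy $\langle u_0\rangle_R\le\e_1$ for some $R\in(0,\infty]$, and let $u$ be the Koch-Tataru solution of the Navier-Stokes equations. There is $T>0$, with $T=\infty$ if $R=\infty$, such that every Leray-Hopf solution $v$, with any initial value $v_0$, satisfies
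\[
\|v(t)-u(t)\|_2\le C\|v_0-u_0\|_2,\qquad 0\le t<T.
\]
\end{Theorem}

\begin{Remark}
Theorem \ref{T3} applies to every $u_0\in L^2_\sigma\cap\VMO^{-1}$, so it proves Barker's conjecture. Neither theorem assumes a local energy inequality. We do not prove the analogue of Theorem \ref{T2} for (F). We also make no claim about arbitrary large data in $\BMO^{-1}$, which on the torus can generate two different smooth solutions \cite{CP}.
\end{Remark}

\section{Linear Estimates}

In Sections 3 and 4 we have $0<t\le T\le1$. We fix $\alpha=7/8$ and a large ball $B_0\supset\overline\O$. Constants $C$ depend only on $\O$ unless stated otherwise. We often use
\begin{equation}\label{layer}
|B(x,R)\cap\{\rho<s\}|\le CR^2s\qquad(R,s>0).
\end{equation}
A Fourier multiplier has \emph{order zero} if its symbol satisfies $|\partial^a\mathfrak m(\xi)|\le c_a|\xi|^{-|a|}$ for all $a$. Such an operator is bounded on $L^2$ and, modulo constants, on $\BMO$ and $\dot C^\alpha$.

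\subsection{The whole space}
A divergence-free $u_0\in\BMO^{-1}$ equals $\curl\Psi_0$ with $\|\Psi_0\|_{\BMO}\le C\|u_0\|_{\BMO^{-1}}$. Given $Z_0=(\Psi_0,d_0)$ and $N=(G,g)$ on $\R^3$, set
\begin{equation}\label{Z}
H=(H^1,H^2)=\int_0^te^{(t-s)\D}N\,ds,\qquad Z=(\Psi,D)=e^{t\D}Z_0+\cR H,
\end{equation}
where $\cR(G,g)=(\curl(-\D)^{-1}\Dv G,\,g)$. Then $Z_t-\D Z=\cR N$. Thus $\curl\Psi$ solves the Stokes equations in $\R^3$ with force $\Dv G$, and $D_t-\D D=g$.

\begin{Lemma}\label{LZ}
Let $\|Z_0\|_{\BMO}+\|N\|_{Y_T}\le1$. Then $Z=\cT K$ modulo constants, where $\cT$ is a fixed multiplier of order zero, the components of $K$ include those of $H$, and
\begin{equation}\label{K}
\|K\|_\infty+t\|K_t\|_\infty+t^{1+\frac\alpha2}\big([\nabla^2K]_\alpha+[K_t]_\alpha\big)\le C.
\end{equation}
The same bound holds for $Z$ with $\BMO$ in place of $L^\infty$. Moreover $\|\nabla^kZ\|_\infty\le Ct^{-k/2}$ for $k=1,2$, and $\|(\curl\Psi,\nabla D)\|_{X_T}\le C$.
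\end{Lemma}

\begin{proof}
By Fefferman-Stein \cite{FS}, $Z_0=\cT_0K^0$ with $\|K^0\|_\infty\le C$, where $\cT_0$ is formed from the identity and the Riesz transforms. Take $K=(e^{t\D}K^0,H)$ and $\cT=(\cT_0,\cR)$. The first part of $K$ clearly satisfies \eqref{K}.

By the integral term of the $Y_T$ norm and the Gaussian bounds, the contribution of $s<t/2$ to $\nabla^kH$ is at most $C_kt^{-k/2}$. The contribution of $s>t/2$ to $H$ is bounded. Its contributions to $\|\nabla^2H\|_\infty$ and $[\nabla^2H]_\alpha$ are at most
\[
C\int_{t/2}^t(t-s)^{-\frac{1+a}2}\|\nabla N\|_\infty\,ds\le Ct^{-1-\frac a2},\qquad a=0,\alpha .
\]
Since $H_t=\D H+N$, this proves \eqref{K}. The bounds for $Z$ follow, those for $\nabla^kZ$ by interpolation. The integral part of the $X_T$ bound is the linear estimate of \cite[Lemma 3.2]{KT} for $\curl\Psi$ and of \cite[Lemma 3.1]{W} for $\nabla D$.
\end{proof}

\subsection{The Stokes semigroup}
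We use the following theorem of Fr\"ohlich \cite{Fr}. Let $1<q<\infty$, let $\omega$ be a Muckenhoupt $A_q$ weight, and let $|\arg\mu|\le3\pi/4$. Then $z=(\mu+A)^{-1}\PP h$ satisfies
\[
|\mu|\,\|z\|_{L^q_\omega(\O)}+\|z\|_{W^{2,q}_\omega(\O)}\le C\|h\|_{L^q_\omega(\O)},
\]
where $C$ depends only on $\O$, $q$ and a bound for the $A_q$ constant of $\omega$. We transfer this estimate to the Morrey norm
\[
\|h\|_\cM=\sup_{x,R}\Big(R^{-2}\int_{B(x,R)\cap\O}|h|^4\Big)^{1/4}.
\]
By \eqref{layer}, if $|h|\le\varphi(\rho)$ with $\varphi$ nonincreasing, then
\begin{equation}\label{Mor}
\|h\|_\cM\le C\|\varphi\|_{L^4(0,\infty)}.
\end{equation}

\begin{Lemma}\label{LS}
Let $L$ be one of the operators $e^{-tA}\PP$, $tAe^{-tA}\PP$, $\sqrt t\,e^{-tA}\PP\Dv$. Then
\[
\|\nabla^kLh\|_\infty\le Ct^{-\frac k2-\frac18}\|h\|_\cM,\qquad k=0,1.
\]
\end{Lemma}

\begin{proof}
The resolvent estimate, the Dunford integral and the interpolation inequality for first derivatives bound $tAe^{-tA}\PP$ and $t^{k/2}\nabla^ke^{-tA}\PP$, $k\le2$, on $L^q_\omega$. Duality bounds $\sqrt t\,e^{-tA}\PP\Dv$. By the semigroup law, $t^{k/2}\nabla^kL$ is bounded on $L^4_\omega$ for $k\le2$.

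The weights $\omega=(1+|x-x_0|/R)^{-5/2}$ have a common $A_4$ constant. Summing over dyadic annuli gives $\int_\O|h|^4\omega\le CR^2\|h\|_\cM^4$. Hence $t^{k/2}\nabla^kL$ is bounded on $\cM$. Finally, Sobolev's inequality at the scale $r=\sqrt t$ gives $\|z\|_\infty\le Cr^{-1/4}(\|z\|_\cM+r\|\nabla z\|_\cM)$.
\end{proof}

\subsection{The heat semigroup}
The Dirichlet heat kernel $p_t$ and its first two derivatives in $x$ obey Gaussian bounds \cite[Chapter IV, \S16]{LSU}. With symmetry and the semigroup law, these give
\begin{equation}\label{ker}
|\nabla_x^kp_t(x,x')|\le C\min\Big(1,\frac{\rho(x')}{\sqrt t}\Big)t^{-\frac{3+k}2}e^{-c|x-x'|^2/t},\qquad k\le2.
\end{equation}
If $h$ is Lipschitz and vanishes on $\partial\O$, then
\begin{equation}\label{heat2}
\|e^{t\D_\O}h\|_{W^{2,\infty}}\le Ct^{-1/2}\|\nabla h\|_\infty .
\end{equation}
To see this, write $h(x')=(h(x')-h(x))+h(x)$. Then use $|h|\le\rho\|\nabla h\|_\infty$ and $|\nabla^2e^{t\D_\O}1|\le C(t+\rho^2)^{-1}$, which follows from \eqref{ker} and interior estimates.

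\begin{Lemma}\label{LH}
Let $a\in\{1,\frac32\}$ and $|h|\le t^{-a}m_t$. Then $z=\int_0^te^{(t-s)\D_\O}h\,ds$ satisfies $|z|+\sqrt t|\nabla z|\le Ct^{1-a}m_t$.
\end{Lemma}

\begin{proof}
A Gaussian of variance at most $Ct$ maps $m_t$ to a function bounded by $Cm_t$. This settles the part $s>t/2$. For $s<t/2$ we use, in addition, \eqref{ker} and
\[
\min(1,\rho/\sqrt t)\int_0^{t}s^{-a}m_s\,ds\le Ct^{1-a}m_t .
\]
For $\rho\ge\sqrt t$ this follows from $m_s\le s^2\rho^{-4}$. For $\rho\le\sqrt t$ it follows from $\int_0^\infty s^{-3/2}m_s\,ds=C/\rho$.
\end{proof}

\subsection{A lifting operator}
Put $\|\theta\|_*=\|\theta\|_{\BMO}+\|\theta\|_{L^1(B_0)}$. The next lemma is a variant of the classical extension by averaging at a variable scale.

\begin{Lemma}\label{LE}
There is a linear operator $\cE$, from functions on $\R^3$ to functions on $\O$, such that $\theta-\cE\theta\in H^2_0(\O)$ for $\theta\in H^2_{\rm loc}$, and
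\begin{align}
\|\cE\theta\|_{H^k(\O)}&\le C\|\theta\|_{H^k(B_0\setminus\overline\O)},&&k=0,1,2,\label{E1}\\
|\nabla^k\cE\theta|&\le C\rho^{-k}\|\theta\|_*,&&k=1,2,3,\label{E2}\\
|\nabla^k\cE\theta|&\le C(\|\theta\|_*+\|\nabla^k\theta\|_\infty),&&k=1,2,\label{E3}\\
|\nabla^{k+1}\cE\theta|&\le C\rho^{\alpha-1}(\|\theta\|_*+[\nabla^k\theta]_\alpha),&&k=0,2.\label{E4}
\end{align}
\end{Lemma}

\begin{proof}
In an inner collar of $\partial\O$ the function $\rho$ is $C^3$. Choose a smooth field $\nu$ with $\nu\cdot\nabla\rho\le-3$ on $\partial\O$, and $\kappa\in C_c^\infty(B(0,1))$ of integral one. Let $\zeta$ be a cutoff supported in a thin collar and equal to $1$ near $\partial\O$. Define
\[
\cE=\zeta(2\cE_1-\cE_2),\qquad \cE_l\theta(x)=\int\theta\big(x+l\rho(x)(\nu(x)+z)\big)\kappa(z)\,dz .
\]
The maps $x\mapsto x+l\rho(\nu+z)$ fix $\partial\O$ and have Jacobian $1+l(\nu+z)\cdot\nabla\rho\le-1$ there. So, uniformly in $z$, they are $C^3$ diffeomorphisms of a thin collar into $B_0\setminus\overline\O$. This proves \eqref{E1}. On $\partial\O$ we have $\cE_l\theta=\theta$, and $\nabla\cE_l\theta-\nabla\theta$ is proportional to $l$. Hence $\theta-\cE\theta\in H_0^2$.

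The kernel of $\cE_l$ is supported in $|x'-x|\le C\rho(x)$, and its derivatives of order $k\le3$ in $x$ are bounded by $C\rho^{-3-k}$. Also $\cE_l1=1$, and $\cE_l$ maps polynomials to $C^3$ functions. Subtracting from $\theta$ its mean over $B(x,C\rho(x))$ gives \eqref{E2}. Subtracting its Taylor polynomial at $x$ of degree $k-1$ gives \eqref{E3}, and that of degree $k$ gives \eqref{E4}.
\end{proof}

\section{Local Existence}

We first estimate \eqref{mild} for given $G$, $g$ and $f$. Extend $N=(G,g)$ to $\R^3$ by reflection across $\partial\O$ and a cutoff. This increases the $Y_T$ norm by at most a constant factor. Define $Z=(\Psi,D)$ by \eqref{Z}.

\subsection{The Stokes problem}

\begin{Proposition}\label{PS}
Let $u_0$ be divergence-free and supported in $\overline\O$, and let $\|u_0\|_{\BMO^{-1}}+\|G\|_{Y_T}\le1$. If $u$ is given by \eqref{mu}, then $y=u-\curl\Psi$ satisfies
\[
|\nabla^ky|\le C(\rho+\sqrt t)^{-1-k}\quad\text{in }\O,\qquad k=0,1.
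\]
\end{Proposition}

\begin{proof}
The field $y$ solves the Stokes equations in $\O$ without force. Let $\phi_s=e^{-(t-s)A}\phi$ with $\phi\in L^2_\sigma$. By \eqref{mu} and \eqref{Z},
\begin{equation}\label{init}
\begin{split}
\langle y(s),\phi_s\rangle={}&\langle\Psi_0,\curl\phi_0\rangle-\langle e^{s\D}\Psi_0,\curl\phi_s\rangle\\
&-\int_0^s\langle G(s'),\nabla\phi_{s'}\rangle ds'+\langle H^1(s),\nabla\phi_s\rangle\longrightarrow0
\end{split}
\end{equation}
as $s\to0$, because $\phi_s\to\phi_0$ in $C_0^1$ and $G$ is integrable. In the same way $\langle y(s),\phi\rangle\to0$ for $\phi\in C^\infty_{c,\sigma}(\O)$.

\emph{Step 1: uniform bounds.} Subtract from $\Psi$ its mean over $B_0$, and put $W=\curl\cE\Psi$. Lemmas \ref{LZ} and \ref{LE} give $|\nabla^kW|\le C(\rho+\sqrt t)^{-1-k}$ for $k=0,1$, and
\[
|W_t|+|\nabla^2W|\le C\min\big(t^{-1}\rho^{-1},\,t^{-1-\frac\alpha2}\rho^{\alpha-1}\big).
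\]
Since $4(1-\alpha)<1$, \eqref{Mor} yields
\[
\|W\|_\cM\le Ct^{-\frac38},\qquad\|\nabla W\|_\cM\le Ct^{-\frac78},\qquad\|W_t-\D W\|_\cM\le Ct^{-\frac{11}8}.
\]
The field $z=y+W=u-\curl(\Psi-\cE\Psi)$ lies in $V$ and solves $z_t+Az=\PP(W_t-\D W)$. Write Duhamel's formula from a time $s_0>0$ and integrate the term $W_t$ by parts on $(s_0,t/2)$. The terms at $s_0$ add up to $e^{-(t-s_0)A}\PP y(s_0)$, which tends weakly to zero by \eqref{init}. Hence
\begin{align*}
z(t)={}&e^{-\frac t2A}\PP W(t/2)-\int_0^{t/2}\big(Ae^{-(t-s)A}\PP W+e^{-(t-s)A}\PP\Dv\nabla W\big)ds\\
&+\int_{t/2}^te^{-(t-s)A}\PP(W_s-\D W)\,ds .
\end{align*}
By Lemma \ref{LS}, each term contributes at most $Ct^{-(1+k)/2}$ to $\|\nabla^kz\|_\infty$. Therefore
\begin{equation}\label{yinf}
\|\nabla^ky\|_\infty\le Ct^{-(1+k)/2},\qquad k=0,1.
\end{equation}

\emph{Step 2: away from the boundary, $y$ is nearly a gradient.} For $\phi\in C^\infty_{c,\sigma}(\O)$ we have
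\begin{equation}\label{yweak}
\langle y(t),\phi\rangle=\int_0^t\langle y,\D\phi\rangle\,ds .
\end{equation}
Thus $\curl y$, extended by zero to $t<0$, solves the heat equation in $\O\times(-\infty,T)$. By \eqref{yinf}, the mean of $|y|$ over $B(x,\rho)\times(t-\rho^2,t)$, $\rho=\rho(x)$, is at most $C\sqrt t\rho^{-2}$. Interior estimates give $|\nabla^k\curl y|\le C_k\sqrt t\rho^{-3-k}$. Hence $\Upsilon=-\int_0^t\curl\curl y\,ds$ satisfies
\begin{equation}\label{Ups}
|\nabla^k\Upsilon|\le Ct^{3/2}\rho^{-4-k},\qquad k=0,1.
\end{equation}
By \eqref{yweak}, $y=\Upsilon+\nabla\pi$ with $\pi$ harmonic.

For a small fixed $c>0$, the sets $\O\cap\{\rho>c\sqrt t\}$ are uniformly Lipschitz domains, and $|\nabla\pi|\le Ct^{-1/2}$ on them. Extend $\pi$ from this set to a function $\hat\pi$ with Lipschitz constant $Ct^{-1/2}$. Then
\begin{equation}\label{yhat}
|y-\nabla\hat\pi|\le Ct^{-1/2}m_t\quad\text{in }\O .
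\end{equation}

\emph{Step 3: decay.} Let $x_0\in\O$ and $\ell=\rho(x_0)\ge\sqrt t$. Let $\varphi$ be a unit vector $\mathbf e$ times a standard radial mollifier supported in $B(x_0,\ell/2)$. By \eqref{Ups} and the mean value property, $|y(x_0)\cdot\mathbf e-\langle y,\varphi\rangle|\le C/\ell$. Also $|\langle\curl\Psi,\varphi\rangle|\le C\|\Psi\|_{\BMO}/\ell$. We claim that
\begin{equation}\label{claim}
|\langle u,\varphi\rangle|\le C/\ell .
\end{equation}

Write $\phi=\PP\varphi=\varphi-\nabla\psi$, where $\D\psi=\Dv\varphi$ with zero Neumann data. The gradient of the Neumann function of $\O$ is bounded by $C|x-x'|^{-2}$. This bound and the local Schauder estimates give
\[
|\nabla^k\psi|\le C(\ell+|x-x_0|)^{-2-k},\qquad k=0,1,2.
\]
By \eqref{layer},
\begin{equation}\label{mint}
\int_{\R^3}t^{-1/2}m_t\,(\ell+|x-x_0|)^{-3}dx\le C/\ell .
\end{equation}
Now $\curl\Psi$ differs from $e^{t\D}u_0+\Dv H^1$ by a gradient, and $\phi$ is orthogonal to gradients. So
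\[
\langle u,\varphi\rangle=\langle u,\phi\rangle=\int_\O(y-\nabla\hat\pi)\cdot\phi+\int_\O\Dv H^1\cdot\phi+\int_\O e^{t\D}u_0\cdot\phi .
\]
The first integral is at most $C/\ell$ by \eqref{yhat} and \eqref{mint}. The second is at most
\[
C\|H\|_\infty\big(\|\nabla\phi\|_{L^1(\O)}+\|\phi\|_{L^1(\partial\O)}\big)\le C/\ell .
\]
For the third, extend $\psi$ by reflection and a cutoff, which preserves the bound on $\nabla\psi$. Since $e^{t\D}u_0$ is divergence-free in $\R^3$, the integral equals
\[
\langle e^{t\D}\Psi_0,\curl\varphi\rangle+\int_{\R^3\setminus\O}e^{t\D}u_0\cdot\nabla\psi .
\]
The first term is at most $C/\ell$. At a point $x\notin\O$ with $\rho(x)\ge\sqrt t$, the support condition on $u_0=\curl\Psi_0$ lets us cut the heat kernel off on $B(x,\rho(x)/2)$. This gives $|e^{t\D}u_0|\le Ct^{-1/2}m_t$ outside $\O$, and \eqref{mint} applies again. This proves \eqref{claim}.

Together with \eqref{yinf}, we have shown $|y|\le C/\rho$ in $\O$. Then $|\nabla\pi|\le C/\rho$ for $\rho\ge\sqrt t/2$. Since $\pi$ is harmonic, $|\nabla^2\pi|\le C\rho^{-2}$ for $\rho\ge\sqrt t$. With \eqref{yinf} and \eqref{Ups}, this finishes the proof.
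\end{proof}

\subsection{The parabolic problems}

\begin{Proposition}\label{PH}
Let $\|d_0\|_{\BMO}+\|g\|_{Y_T}\le1$, $g|_{\partial\O}=0$ and $|f|\le t^{-3/2}m_t$.
\begin{enumerate}
\item If $d_0=0$ outside $\O$ and $d$ is given by \eqref{md}, then $\eta=d-D$ satisfies $|\nabla^k\eta|\le C(\rho+\sqrt t)^{-k}$ for $k=1,2$.
\item If $F$ is given by \eqref{mF}, then $|\nabla^k(F-\nabla D)|\le Ct^{-(1+k)/2}m_t$ for $k=0,1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\chi=\chi_0(\rho/\sqrt t)$, where the cutoff $\chi_0$ equals $1$ near $0$ and has small support.

(1) If $\rho(x)\le\sqrt t$, then $d_0$ vanishes on a fixed fraction of $B(x,2\sqrt t)$. Hence $|e^{t\D}d_0|\le C$ and $|D|\le C$ on the support of $\chi$. The function $\eta+\chi D$ vanishes on $\partial\O$ and tends to $0$ in $L^1$ as $t\to0$. Its source term $(\partial_t-\D)(\chi D)$ is bounded by $Ct^{-1}m_t$. Lemma \ref{LH} gives $|\eta|+\sqrt t|\nabla\eta|\le Cm_t$.

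Restarting \eqref{md} at $t/2$ and using \eqref{heat2}, we get $\|\nabla^2d\|_\infty\le C/t$, hence $|\nabla^2\eta|\le C/t$. Finally, $\eta$ is a bounded solution of the heat equation with zero initial value, so $|\nabla^2\eta|\le C\rho^{-2}$.

(2) The function $F-(1-\chi)\nabla D$ vanishes on $\partial\O$. Its source term $f+(\partial_t-\D)(\chi\nabla D)$ is bounded by $Ct^{-3/2}m_t$. Its initial term in Duhamel's formula vanishes, by the argument for \eqref{init} and because $\|\rho\chi\nabla D\|_1\le C\sqrt t$. Apply Lemma \ref{LH}.
\end{proof}

\subsection{Construction of the solution}
By \eqref{layer}, $\int_0^{r^2}\int_{B(x,r)}(\rho+\sqrt t)^{-2}\le Cr^3$. Hence Lemma \ref{LZ} and Propositions \ref{PS} and \ref{PH} give, for both problems and uniformly in $T\le1$,
\begin{equation}\label{lin}
\|(u,F)\|_{E_T}\le C\Big(\|u_0\|_{\BMO^{-1}}+\|d_0\|_{\BMO}+\|(G,g)\|_{Y_T}+\sup_{t\le T} t^{\frac32}\|m_t^{-1}f\|_\infty\Big).
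\end{equation}
Work in the Banach space of continuous pairs $U=(u,F)$ with $u|_{\partial\O}=0$ and finite $E_T$ norm. Equations \eqref{nonl}--\eqref{mild} have the form $U=U_L+\mathcal B(U,U)$, where $U_L$ is the linear evolution of the data and $\mathcal B$ is bilinear. We have $\|hh'\|_{Y_T}\le C\|h\|_{X_T}\|h'\|_{X_T}$ and $|f|\le C|u||\curl F|$. So \eqref{lin} gives
\begin{equation}\label{bil}
\|\mathcal B(U,U')\|_{E_T}\le C_0\|U\|_{E_T}\|U'\|_{E_T}.
\end{equation}

Split $U_L=U_L'+U_L''$ according to the small and the regular part of the data. Then $\|U_L'\|_{E_T}\le C\e_0$, and $\|U_L''\|_{E_T}=O(\sqrt T)$. For the velocity, and for $F$ in (D), the second bound holds because they are bounded in $W^{1,\infty}$. For $F$ in (F), repeat the proof of Proposition \ref{PH}(2) with $\nabla D$ and $\nabla^2D$ bounded, using Lemma \ref{LH} with $a=1$. Fix $T$ so small that
\begin{equation}\label{Tchoice}
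\|U_L''\|_{E_T}\le\e_0\qquad\text{and, for (D),}\qquad\sup_{t\le T}\|U_L''\|_{W^{1,\infty}}\le\e_0T^{-1/2}.
\end{equation}
Let $\delta_0=1/(4C_0)$. For small $\e_0$, the map $U\mapsto U_L+\mathcal B(U,U)$ is a contraction of the ball of radius $\delta_0$. Its iterates $U^{j}$, with $U^0=0$, converge to a strong solution with $\|U\|_{E_T}\le C\e_0$, and they obey the same bound.

\subsection{Uniqueness}
By \eqref{bil}, two solutions with $E_{T'}$ norm at most $\delta_0$ agree on $(0,T']$. After $T'$ both are bounded in $W^{1,\infty}$, so they agree by the usual $L^2$ estimate of the difference. This proves Theorem \ref{T1}(1).

\section{Global Existence}

Since $\O$ is bounded, both semigroups decay exponentially. By Lemma \ref{LS}, \eqref{ker} and \eqref{heat2}, there is $\lambda>0$ such that for all $t>0$
\begin{align*}
\|e^{-tA}\PP h\|_{W^{1,\infty}}+\|e^{t\D_\O}h\|_{W^{1,\infty}}&\le Ct^{-5/8}e^{-2\lambda t}\|h\|_\infty,\\
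\|e^{t\D_\O}h\|_{W^{2,\infty}}&\le Ct^{-1/2}e^{-2\lambda t}\|\nabla h\|_\infty\quad\text{if }h|_{\partial\O}=0.
\end{align*}
Let $\|U\|_{E}$ denote the left side of \eqref{glob}. For $s\ge1/2$, the sources in $\mathcal B(U,U')$ satisfy
\[
\|(\Dv G,\nabla g,f)(s)\|_\infty\le Ce^{-2\lambda s}\|U\|_E\|U'\|_E .
\]
For $t\ge1$, restart \eqref{mild} at time $1/2$, where \eqref{lin} applies. We obtain $\|U_L\|_E\le C\e$ and $\|\mathcal B(U,U')\|_E\le C\|U\|_E\|U'\|_E$. After decreasing $\e_0$, the contraction principle proves part (2).

For part (3), give the space $\mathcal W(0,T)=W^{1,p}(0,T;L^q)\cap L^p(0,T;W^{2,q})$ its usual norm plus that of $L^\infty(0,T;L^q)$. The sources are bounded by $C(|U||\nabla U'|+|U'||\nabla U|)$. Moreover
\[
\|\nabla U\|_\infty\le C\|U\|_q^{1-\vartheta}\|U\|_{W^{2,q}}^\vartheta,\qquad\vartheta=\tfrac12+\tfrac3{2q}<1.
\]
As in \cite[Section 4]{HW}, maximal regularity gives $U_L\in\mathcal W(0,1)$ and
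\[
\|\mathcal B(U,U')\|_{\mathcal W(0,T)}\le C_{p,q}T^{(1-\vartheta)/p}\|U\|_{\mathcal W(0,T)}\|U'\|_{\mathcal W(0,T)}.
\]
So the same iterates $U^j$ converge in $\mathcal W(0,T_0)$ for some $T_0>0$. After $T_0$ the sources are bounded. They therefore lie in $L^p(0,T;L^q)$ for every $T$, and maximal regularity completes the proof of Theorem \ref{T1}.

\section{Weak-Strong Uniqueness}

Let $(u,d)$ and $(v,n)$ be as in Theorem \ref{T2}, and write $\e=\e_0$. Let $T$ be as in \eqref{Tchoice} in case (1), and $T=1$ in case (2). Form $Z=(\Psi,D)=\cT K$ from the small part of the data and from the extension of the nonlinear terms $N=(G,g)$ of $(u,d)$. The bounds of Lemma \ref{LZ} hold with a factor $\e$, and $\|N\|_\infty\le C\e/t$.

Put $\varrho=\min(\rho,\sqrt T)$. By Propositions \ref{PS} and \ref{PH} and by \eqref{Tchoice}, on $\O\times(0,T]$ we have
\begin{equation}\label{struct}
\begin{gathered}
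u=\curl\Psi+y,\qquad d=D+\eta,\qquad|(u,\nabla d)|\le C\e t^{-1/2},\\
|(y,\nabla\eta)|+\sqrt t\,|\nabla(y,\nabla\eta)|\le C\e/\varrho .
\end{gathered}
\end{equation}
Here $y$ and $\eta$ include the evolution of the regular data. We extend elements of $V$ by zero and use the norm $\|w\|_V^2=\|\nabla w\|_2^2+T^{-1}\|w\|_2^2$. Hardy's inequality gives $\|w/\varrho\|_2\le C\|w\|_V$.

\subsection{Energy relations}

\begin{Lemma}\label{LC}
We have $(u,\nabla d)\in C([0,T];L^2)$, with initial value $(u_0,\nabla d_0)$.
\end{Lemma}

\begin{proof}
For Problem (D),
\[
\|\mathcal B(U,U')(t)\|_2\le C\int_0^t(t-s)^{-\frac12}\big\||U||U'|\big\|_2\,ds\le C\sup_{s\le t}\sqrt s\,\big\||U||U'|\big\|_2 .
\]
Suppose $U^j\in C([0,T];L^2)$. Then $\sqrt s\,U^j(s)$ is bounded and tends to zero in $L^2$, so $\sqrt s\,\||U^j|^2\|_2\to0$ as $s\to0$. Hence $U^{j+1}\in C([0,T];L^2)$, with the right initial value. The same estimate gives
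\[
\|U^{j+1}-U^j\|_{L^\infty L^2}\le C\e\|U^j-U^{j-1}\|_{L^\infty L^2}.
\]
So the iterates converge in $C([0,T];L^2)$.
\end{proof}

Fix $\tau\in(0,T)$. Consider a pair $(\tilde u,\tilde d)\in L^\infty(\tau,T;V\times(H^2\cap H_0^1))$ with $(\tilde u_t,\tilde d_t)\in L^2(\tau,T;V'\times L^2)$ and with $(\tilde u,\nabla\tilde d)$ bounded. Put
\[
w=v-\tilde u,\qquad z=n-\tilde d,\qquad\cH=\tfrac12\|(w,\nabla z)\|_2^2,
\]
and define the residuals $R_1\in V'$ and $R_2\in L^2$ by
\[
R_1=\tilde u_t+v\cdot\nabla\tilde u-\D\tilde u+\Dv(\nabla\tilde d^\top\nabla\tilde d),\qquad R_2=\tilde d_t+v\cdot\nabla\tilde d-\D\tilde d .
\]

\begin{Lemma}\label{LR}
The function $\cH+\Lambda$ is absolutely continuous on $[\tau,T]$, and
\begin{equation}\label{rel}
\begin{split}
&\frac d{dt}(\cH+\Lambda)+\frac12\|(\nabla w,\D z)\|_2^2\\
&\qquad\le C\|(\tilde u,\nabla\tilde d)\|_\infty^2\|\nabla z\|_2^2+|\langle R_1,w\rangle|+C\|R_2\|_2^2 .
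\end{split}
\end{equation}
\end{Lemma}

\begin{proof}
The term $\frac12\|(v,\nabla n)(t)\|_2^2$ cancels in $\cH+\Lambda$. Since $(v_t,n_t)\in L^{4/3}(0,T;V'\times L^2)$, the product rule applies to the remaining terms. For almost every $t$ the equations give $\langle v_t,v\rangle-\langle n_t,\D n\rangle=-\|(\nabla v,\D n)\|_2^2$. Hence the derivative of $\cH+\Lambda$ is $\langle w_t,w\rangle-\langle z_t,\D z\rangle$. Insert
\begin{align}
w_t+v\cdot\nabla w-\D w&=-\Dv(\nabla n^\top\nabla n-\nabla\tilde d^\top\nabla\tilde d)-R_1\quad\text{in }V',\notag\\
z_t+v\cdot\nabla z-\D z&=-R_2,\label{zeq}
\end{align}
and use $\int\nabla z^\top\nabla z:\nabla w=-\int(w\cdot\nabla z)\cdot\D z$. The derivative equals
\begin{align*}
-\|(\nabla w,\D z)\|_2^2&+\int(\tilde u\cdot\nabla z)\cdot\D z+\int(\nabla z^\top\nabla\tilde d+\nabla\tilde d^\top\nabla z):\nabla w\\
&-\langle R_1,w\rangle+\int R_2\cdot\D z .
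\end{align*}
Young's inequality gives \eqref{rel}.
\end{proof}

\subsection{Transport and singular integrals}
Let $b\in L^\infty(\tau,T;H^1\cap W^{1,\infty}(\R^3))$ be divergence-free. Let $S_th$ be the solution at time $t$ of the transport equation with velocity $b$ and value $h$ at time $\tau$, and put $\delta_t=S_t-I$. If $h$ depends on time, $S_th$ means $S_t(h(t))$.

The operator $S_t$ is composition with a measure-preserving bi-Lipschitz map. So it respects products, and $\delta_t$ annihilates constants. For fixed $h$, the function $\delta_th$ solves the transport equation with source $-b\cdot\nabla h$. Hence
\begin{equation}\label{del}
\|\delta_th\|_2\le\int_\tau^t\|b(s)\cdot\nabla h\|_2\,ds .
\end{equation}
The next estimate is of Calder\'on commutator type; compare \cite{SSS,Le}. We prove the form that we need.

\begin{Lemma}\label{LK}
Let $M$ be a multiplier of order zero and $h\in W^{1,\infty}(\R^3)$. Then
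\begin{align}
\|M\Dv(bh)-\Dv(b\,Mh)\|_2&\le C\|h\|_\infty\|\nabla b\|_2,\label{com1}\\
\|M\delta_th-\delta_tMh\|_2&\le C\|h\|_\infty\int_\tau^t\|\nabla b\|_2\,ds,\label{com2}
\end{align}
where $C$ depends only on the bounds $c_a$ for the symbol $\mathfrak m$.
\end{Lemma}

\begin{proof}
In \eqref{com1} we may assume $h\in L^2$. Indeed, if $h$ is cut off at radius $R\to\infty$, then $bh$ converges in $L^2$ and $Mh$ converges in $L^2_{\rm loc}$ modulo constants. Decompose $b=\sum b_k$ and $h=\sum h_l$ into homogeneous Littlewood-Paley blocks.

For $l\ge k+3$, the frequencies $\xi$ of $b_k$ and $\xi'$ of $h_l$ satisfy $|\xi|\le|\xi'|/2$. Since $\Dv b=0$, the commutator multiplies $\hat h_l(\xi')$ by
\[
\big(\mathfrak m(\xi+\xi')-\mathfrak m(\xi')\big)\,i\xi'\cdot\hat b_k(\xi)=\sum_j\Big(\int_0^1\partial_j\mathfrak m(\xi'+s\xi)\,ds\Big)\,\xi'\cdot\widehat{\partial_jb_k}(\xi).
\]
So the sum of these terms is a Coifman-Meyer multiplier applied to $(\nabla b,h)$. Such multipliers map $L^2\times L^\infty$ to $L^2$ \cite{CM}.

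For $l\le k+2$ we estimate the two terms separately. Let $h'$ be $h$ or $Mh$, so that $\|h'_l\|_\infty\le C\|h\|_\infty$. The function
\[
a_k=\sum_{l\le k+2}b_k\cdot\nabla h_l'=\sum_{l\le k+2}\Dv(b_kh'_l)
\]
has $L^2$ norm at most $C2^k\|b_k\|_2\|h\|_\infty$, and its blocks of index $j>k+5$ vanish. Only $|l-k|\le2$ contributes to a block of index $j<k-5$, and there we use the divergence form. Thus the $j$-th block of $a_k$ has norm at most $C2^{j-k}\|\nabla b_k\|_2\|h\|_\infty$ for all $j\le k+5$. Young's inequality for series gives $\|\sum a_k\|_2\le C\|\nabla b\|_2\|h\|_\infty$. This proves \eqref{com1}.

The function $\omega=M\delta_th-\delta_tMh$ vanishes at $t=\tau$ and satisfies
\[
\omega_t+\Dv(b\omega)=\Dv(b\,MS_th)-M\Dv(b\,S_th).
\]
Integrating along the flow and using \eqref{com1} gives \eqref{com2}.
\end{proof}

\subsection{Construction of the comparison pair}
Let $\varphi\in C_c^\infty(B(0,2))$ be radial and equal to $1$ on $B(0,1)$, and let $P_j$ have the symbol $\varphi(2^{-j}\sqrt t\,\xi)$. Set
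\[
K_0=P_0K,\qquad K_j=(P_j-P_{j-1})K\quad(j\ge1),\qquad M_j=P_{j+1}\cT .
\]
By \eqref{K} and Bernstein's inequality,
\begin{equation}\label{Kj}
4^j\|K_j\|_\infty+2^j\sqrt t\,\|\nabla K_j\|_\infty+t\|\partial_tK_j\|_\infty\le C\e2^{-j\alpha}.
\end{equation}
We have $Z=\sum_{j\ge0}M_jK_j$ modulo constants. The sum over $j\ge1$ converges uniformly for $t\ge\tau$, also after applying $\nabla$, $\nabla^2$ or $\partial_t$. The operators $t\partial_tM_j$ and $(2^{-j}\sqrt t\,\nabla)^kM_j$, $k\le2$, have order zero uniformly in $j$ and $t$. For $k=1,2$ the latter are also uniformly bounded on $L^\infty$.

For $b\in L^\infty(\tau,T;V\cap W^{1,\infty})$ define
\begin{equation}\label{def}
\begin{gathered}
\theta=(\theta^1,\theta^2)=\sum_{j\ge0}M_j\delta_tK_j,\qquad\tilde Z=(\tilde\Psi,\tilde D)=Z+\theta,\\
\tilde u=u+\curl(\theta^1-\cE\theta^1),\qquad\tilde d=d+\theta^2-\cE\theta^2 .
\end{gathered}
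\end{equation}
Thus $\tilde Z=\sum M_jS_tK_j$ modulo constants.

The flow of $b$ is the identity outside $\O$. So $\delta_th$ vanishes there, and $\|\delta_th\|_2\le C\|h\|_\infty$. By \eqref{Kj}, $\theta\in L^\infty(\tau,T;H^2)$ and $\theta_t\in L^\infty(\tau,T;L^2)$. Since $S_t$ preserves the $L^\infty$ norm, we have for every $b$
\[
\|\theta\|_*+\|\tilde Z\|_{\BMO}+\sqrt t\,\|\nabla\theta\|_\infty+t\|\nabla^2\theta\|_\infty\le C\e .
\]
With \eqref{struct}, \eqref{E2} and \eqref{E3}, this gives
\begin{equation}\label{tb}
|(\tilde u,\nabla\tilde d)|\le C\e t^{-1/2},\qquad|\tilde u-\curl\tilde\Psi|+|\nabla\tilde d-\nabla\tilde D|\le C\e/\varrho .
\end{equation}
By Lemma \ref{LE}, $(\tilde u,\tilde d)$ is admissible in Lemma \ref{LR}. It equals $(u,d)$ at $t=\tau$. By \eqref{E1}, \eqref{del} and \eqref{Kj},
\begin{equation}\label{close}
\|(\tilde u-u,\nabla\tilde d-\nabla d)(t)\|_2\le C\|\theta\|_{H^1}\le\frac{C\e}t\int_\tau^t\|b\|_2\,ds .
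\end{equation}

We now choose $b$. Let $\Pi$ be the spectral projection of $A$ onto $[0,1/\tau]$. It maps $L^2_\sigma$ boundedly into $V\cap W^{1,\infty}$.

\begin{Lemma}\label{Lb}
There is $b$ such that $b=\Pi(v-\tilde u)$ on $[\tau,T]$.
\end{Lemma}

\begin{proof}
Consider the ball of radius $r=2\|v-u\|_{L^\infty L^2}$ in $L^\infty(\tau,T;\Pi L^2_\sigma)$. By \eqref{close}, the map $b\mapsto\Pi(v-\tilde u)$ preserves this ball when $C\e\le1/2$. If $b$ and $b'$ lie in the ball, their Lipschitz constants are bounded in terms of $\tau$ and $r$. Hence
\[
\|(S_t-S'_t)h\|_2\le\int_\tau^t\|(b-b')\cdot\nabla S_s'h\|_2\,ds\le C_{\tau,r}\|\nabla h\|_\infty\int_\tau^t\|b-b'\|_2\,ds .
\]
As in \eqref{close}, it follows that $\|(\tilde u-\tilde u')(t)\|_2\le C_{\tau,r}\int_\tau^t\|b-b'\|_2\,ds$. So the map is a contraction for the norm $\sup_te^{-\mu t}\|b(t)\|_2$ when $\mu$ is large.
\end{proof}

From now on $b=\Pi w$ is this field, and all constants are independent of $\tau$ and of $(v,n)$. The spectral theorem gives
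\begin{equation}\label{bw}
\|b\|_2\le\|w\|_2,\qquad\|b\|_V\le\|w\|_V,\qquad\|w-b\|_2\le\sqrt\tau\,\|\nabla w\|_2 .
\end{equation}

\subsection{Estimate of the residuals}
Put
\[
\beta(t)=\int_\tau^t\|w\|_V\,ds,\qquad\gamma(t)=\|w(t)\|_V+\beta(t)/t .
\]

\begin{Lemma}\label{Lres}
For almost every $t\in(\tau,T)$ we have $\|R_2\|_2\le C\e\gamma$, and $|\langle R_1,\phi\rangle|\le C\e\gamma\|\nabla\phi\|_2$ for all $\phi\in V$.
\end{Lemma}

\begin{proof}
We write $O(a)$ for a function whose $L^2$ norm is at most $Ca$.

\emph{Step 1: the equation for $\theta$.} Apply \eqref{com2} to $\nabla^kM_j$ and sum, using \eqref{Kj}. This gives
\begin{equation}\label{th1}
\nabla^k\theta=\delta_t\nabla^kZ+O(\e t^{-k/2}\beta),\qquad k=0,1,2.
\end{equation}
Differentiating \eqref{def} in time, we find
\[
\theta_t=\sum_j\big((\partial_tM_j)\delta_tK_j+M_j\delta_t\partial_tK_j-M_j\Dv(b\,S_tK_j)\big).
\]
Apply \eqref{com2} to the first two terms and \eqref{com1} to the third. Then
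\begin{equation}\label{th2}
\theta_t=\delta_tZ_t-b\cdot\nabla\tilde Z+O(\e\gamma).
\end{equation}
Outside $\O$ only the error terms of \eqref{th1} and \eqref{th2} remain. So \eqref{E1} gives
\begin{equation}\label{th3}
\|\cE\theta\|_{H^k}\le C\e t^{-k/2}\beta\quad(k=1,2),\qquad\|\cE\theta_t\|_2\le C\e\gamma .
\end{equation}
By \eqref{com2}, $\delta_t(Z_t-\D Z)=\delta_t\cR N=\cR\delta_tN+O(\e\beta/t)$. Therefore, in $\O$,
\begin{equation}\label{th4}
(\partial_t-\D)(\theta-\cE\theta)=\cR\delta_tN-b\cdot\nabla\tilde Z+O(\e\gamma).
\end{equation}

\emph{Step 2: the nonlinear terms.} We have
\[
\tilde u-S_tu=(\curl\theta^1-\delta_t\curl\Psi)-\curl\cE\theta^1-\delta_ty=O(\e t^{-1/2}\beta).
\]
Here we used \eqref{th1} and \eqref{th3} for the first two terms, and \eqref{del}, \eqref{struct} and Hardy's inequality for the third. In the same way $\nabla\tilde d-S_t\nabla d=O(\e t^{-1/2}\beta)$.

Let $\tilde N=(\tilde G,\tilde g)$ be formed from $(\tilde u,\nabla\tilde d)$ as in \eqref{nonl}. Since $S_t$ respects products, \eqref{struct} and \eqref{tb} give
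\begin{equation}\label{NN}
\tilde N-S_tN=O(\e\beta/t)\quad\text{in }\O .
\end{equation}

\emph{Step 3: the director.} We have $R_2=\tilde d_t-\D\tilde d-\tilde g+w\cdot\nabla\tilde d$ and $d_t-\D d=g$. By \eqref{th4},
\[
R_2=(S_tg-\tilde g)+(w-b)\cdot\nabla\tilde d+b\cdot\nabla(\tilde d-\tilde D)+O(\e\gamma).
\]
Each term is $O(\e\gamma)$, by \eqref{NN}, \eqref{tb}, \eqref{bw}, Hardy's inequality and $\tau\le t$.

\emph{Step 4: the velocity.} By density we may take $\phi\in C^\infty_{c,\sigma}(\O)$. We have $R_1=\tilde u_t-\D\tilde u-\Dv\tilde G+w\cdot\nabla\tilde u$. The first component of $\cR\delta_tN$, paired with $\curl\phi$, gives $-\int\delta_tG:\nabla\phi$. So by \eqref{th4}, up to an error $C\e\gamma\|\nabla\phi\|_2$, the number $\langle R_1,\phi\rangle$ equals
\[
\int(\tilde G-S_tG):\nabla\phi+\int(w\cdot\nabla\tilde u)\cdot\phi-\int(b\cdot\nabla\tilde\Psi)\cdot\curl\phi .
\]
The first integral is controlled by \eqref{NN}. With the Levi-Civita symbol $\epsilon_{ijl}$, integration by parts gives
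\[
\int(b\cdot\nabla\tilde\Psi)\cdot\curl\phi=\int(b\cdot\nabla\curl\tilde\Psi)\cdot\phi-\epsilon_{ijl}\int\tilde\Psi_l\,\partial_jb\cdot\nabla\phi_i .
\]
Since $\Dv\partial_jb=0$, the div-curl lemma \cite{CLMS} bounds the Hardy space norm of $\partial_jb\cdot\nabla\phi_i$ by $C\|\nabla b\|_2\|\nabla\phi\|_2$. By duality with $\BMO$, the last term is at most $C\e\gamma\|\nabla\phi\|_2$. What remains is
\[
\int(w\cdot\nabla\tilde u-b\cdot\nabla\curl\tilde\Psi)\cdot\phi=-\int\big((w-b)\cdot\nabla\phi\big)\cdot\tilde u-\int(b\cdot\nabla\phi)\cdot(\tilde u-\curl\tilde\Psi).
\]
This is bounded by $C\e\gamma\|\nabla\phi\|_2$ as in Step 3.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Define the finite quantity
\[
Q=\sup_{[\tau,T]}(\cH+\Lambda)+\int_\tau^T\|(\nabla w,\D z)\|_2^2\,dt .
\]
Since $\Lambda\ge0$, we have $\int_\tau^T\|w\|_V^2\,dt\le CQ$. Hardy's inequality in time then gives $\int_\tau^T\gamma^2dt\le CQ$.

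Testing \eqref{zeq} with $z$ gives $\|z(t)\|_2\le\|z(\tau)\|_2+C\e\int_\tau^t\gamma\,ds$. Also $\|\nabla z\|_2^2\le\|z\|_2\|\D z\|_2$. A second use of Hardy's inequality in time yields
\[
\int_\tau^T\frac{\|\nabla z\|_2^2}t\,dt\le\int_\tau^T\Big(\frac{\|z\|_2^2}{t^2}+\|\D z\|_2^2\Big)dt\le\frac{2\|z(\tau)\|_2^2}\tau+CQ .
\]
Now integrate \eqref{rel}, using \eqref{tb} and Lemma \ref{Lres}:
\[
Q\le C\big(\cH(\tau)+\Lambda(\tau)+\tau^{-1}\|z(\tau)\|_2^2\big)+C\e Q .
\]
For small $\e_0$ the last term is absorbed.

It remains to let $\tau\to0$. Weak continuity and \eqref{Lam} imply that $(v,\nabla n)(\tau)\to(v_0,\nabla d_0)$ in $L^2$ and $\Lambda(\tau)\to0$. By Lemma \ref{LC}, $\cH(\tau)\to\frac12\|v_0-u_0\|_2^2$. The difference $n-d$ vanishes at $t=0$ and satisfies
\[
(\partial_t+v\cdot\nabla-\D)(n-d)=-(v-u)\cdot\nabla d .
\]
Hence $\|z(\tau)\|_2\le C\e\sqrt\tau\sup_{s\le\tau}\|(v-u)(s)\|_2$. Thus $\limsup_{\tau\to0}Q\le C\|v_0-u_0\|_2^2$.

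By \eqref{close} and \eqref{bw}, $\|(\tilde u-u,\nabla\tilde d-\nabla d)\|_2^2\le CQ$ on $[\tau,T]$. We conclude that
\[
\|(v-u,\nabla n-\nabla d)(t)\|_2^2+\Lambda(t)\le C\|v_0-u_0\|_2^2,\qquad0<t\le T.
\]

In case (2) we continue for $t\ge1$ by applying Lemma \ref{LR} with $(\tilde u,\tilde d)=(u,d)$. Then $R_1=w\cdot\nabla u$ and $R_2=w\cdot\nabla d$, so
\[
\frac d{dt}(\cH+\Lambda)\le C\|(u,\nabla d)\|_\infty^2(\cH+\Lambda).
\]
The coefficient is integrable on $(1,\infty)$ by \eqref{glob}. Gr\"onwall's inequality gives \eqref{stab} for all $t$. \qed

\subsection{Proof of Theorem \ref{T3}}
If $R=\infty$, put $u_0'=u_0$ and $u_0''=0$. Otherwise put $u_0''=e^{R\D}u_0$ and $u_0'=u_0-u_0''$. The field $u_0''$ is bounded together with all its derivatives. The mean value inequality gives $\|e^{t\D}u_0\|_\infty\le C\e_1t^{-1/2}$ for $t\le R$. Therefore $\|u_0''\|_\infty\le C\e_1R^{-1/2}$, and for $t\ge R$
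\[
\|e^{t\D}u_0'\|_\infty\le\int_t^{t+R}\|\D e^{s\D}u_0\|_\infty\,ds\le C\e_1\sqrt R/t .
\]
It follows that $\|u_0'\|_{\BMO^{-1}}\le C\e_1$.

On $\R^3$, Lemma \ref{LZ} alone gives \eqref{bil}. So the iteration of Section 4.3 produces the Koch-Tataru solution on an interval $(0,T]$, with $T=1$ if $R=\infty$. It satisfies \eqref{struct} with $\e=C\e_1$, $d=0$, $y=e^{t\D}u_0''$ and $\varrho=\sqrt T$.

Now repeat Sections 6.1--6.5 with $\O=\R^3$, $n=d=0$ and $\cE=0$. The projection $\Pi$ becomes the Fourier truncation to $|\xi|^2\le1/\tau$. The boundedness of $\O$ was used on $(0,T]$ only for $\cE$ and for the qualitative regularity of $u$ and $\theta$. For $t\ge\tau$, the bounded finite-energy solution $u$ lies in every $H^k$. Hence all spatial derivatives of $K$ and $K_t$ are bounded there, and $K_j$ and $\partial_tK_j$ decay faster than any power of $2^{-j}$. By \eqref{del}, we again have $\theta\in L^\infty(\tau,T;H^2)$ and $\theta_t\in L^\infty(\tau,T;L^2)$.

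This proves the estimate on $[0,T]$ with an absolute constant. When $R=\infty$, the hypothesis and the estimate are invariant under the Navier-Stokes scaling, so the estimate holds for all $t$. \qed

\end{document}
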